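\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ebar}{\overline{\varepsilon}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Ob}{O_{\partial}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newenvironment{pf}[1]{\begin{itemize}\item \textit{Proof#1:}}{\hfill$\square$\end{itemize}}

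\begin{document}

\title[Quantum Dispersive Shock Waves for Periodic Benjamin-Ono]{Quantum Dispersive Shock Waves and Airy$_\beta$ Fronts\\ for the Periodic Benjamin-Ono Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we determine the fronts of the shock waves of the quantum periodic Benjamin-Ono equation, at every value of the coupling, for coherent states around smooth classical data. First, as the dispersion $\eps_1+\eps_2$ and Planck's constant $-\eps_1\eps_2$ vanish, we show that at all times the quantum field concentrates on the signed sum of the branches of the multivalued dispersionless solution, with Gaussian fluctuations carried by the characteristics. Next, we prove our main result: at a front of the shock, the field resolves into point charges on top of its vacuum fluctuations. At a leading front the charges equal $2\pi\eps_1$ and their positions converge to the Airy$_\beta$ process with $\beta=-2\eps_1/\eps_2$. At a trailing front they equal $2\pi\eps_2$ and their positions converge to the Airy$_{4/\beta}$ process. This establishes at the fronts the fractional charge quantization predicted by Bettelheim-Abanov-Wiegmann. The proof uses a quantum form of G\'erard's explicit formula to compare the time-evolved field, as an operator, with the Nazarov-Sklyanin hierarchy around sinusoidal data.
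\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Statement of Results}\label{SECIntro}

\noindent The classical Benjamin-Ono equation for a real field $v(x,t)$ of period $2\pi$ in $x$ is
\begin{equation}\label{BO}
\partial_t v+v\,\partial_x v=\tfrac{\ebar}{2}J[\partial_x^2v],\qquad Je^{\ii kx}=-\ii\operatorname{sgn}(k)e^{\ii kx}.
\end{equation}
When $\ebar$ is small, smooth data steepen until a breaking time and then form a dispersive shock wave. Moll \cite{Moll1} found the small dispersion limit of the conserved quantities of (\ref{BO}). That paper closes with the proposal, from \cite{Moll0}, that the quantum equation with coherent initial states regularizes (\ref{BO}) for the critical random data $v+\hbar^{1/2}G$, where $G$ is a Gaussian field. The quantum equation is also a model of the edge of a fractional quantum Hall state, and Bettelheim-Abanov-Wiegmann \cite{BAW} predicted that its shock waves break up into pulses of quantized, possibly fractional, charge.\\
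\\
\noindent In this paper we study the quantum field itself, before and after the breaking time. In \S[\ref{SECquantum}] we recall the quantum equation and in \S[\ref{SECfronts}] we define fronts. In \S[\ref{SECfirst}] we state Theorem [\ref{THM1}], which describes the field at macroscopic scale. In \S[\ref{SECsecond}] we state our main result, Theorem [\ref{THM2}], which describes the field at a front. An outline is in \S[\ref{SECoutline}] and a comparison with previous work is in \S[\ref{SECcomments}].

\subsection{Quantum Benjamin-Ono Equation: Fields and Coherent States}\label{SECquantum}
Throughout,
\[
\eps_2<0<\eps_1,\qquad \ebar=\eps_1+\eps_2,\qquad \hbar=-\eps_1\eps_2 .
\]
We write $g_k=\int_0^{2\pi}e^{-\ii kx}g(x)\frac{dx}{2\pi}$ for Fourier coefficients. Inner products are linear in the first slot.

\begin{definition}
The Fock space $\mathcal F$ is the Hilbert space completion of $\C[V_1,V_2,\ldots]$ in which $\Omega=1$ has norm $1$ and, for $k\geq1$, the operators $\alpha_{-k}=V_k$ and $\alpha_k=\hbar k\,\partial/\partial V_k$ are mutually adjoint. Put $\alpha_0=0$. The degree operator, the field and the Hamiltonian are $N=\hbar^{-1}\sum_{k\geq1}\alpha_{-k}\alpha_k$, $\widehat v(x)=\sum_{k\in\Z}\alpha_ke^{\ii kx}$, and
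\begin{equation}\label{Ham}
\widehat H=\frac12\sum_{j,k\geq1}\big(\alpha_{-j}\alpha_{-k}\alpha_{j+k}+\alpha_{-j-k}\alpha_j\alpha_k\big)-\frac{\ebar}{2}\sum_{k\geq1}k\,\alpha_{-k}\alpha_k .
\end{equation}
\end{definition}

\noindent The Hamiltonian is symmetric on each finite-dimensional eigenspace of $N$, hence self-adjoint. Put
\[
\alpha_k(t)=e^{\ii t\widehat H/\hbar}\alpha_ke^{-\ii t\widehat H/\hbar},\qquad \widehat v(x,t)=\sum_k\alpha_k(t)e^{\ii kx},\qquad \widehat v_t[g]=\int_0^{2\pi}g(x)\widehat v(x,t)\frac{dx}{2\pi}.
\]
The field $\widehat v(x,t)$ solves (\ref{BO}) as an operator equation \cite{AW,NaSk}. For smooth real $g$, $\widehat v_t[g]$ is self-adjoint, and its \textit{law} in a state is its spectral measure at that state. The case $\ebar=0$ is that of free fermions. All other values of the coupling $\eps_1/\eps_2$ are interacting.

\begin{definition}
For $v$ real, smooth, $2\pi$-periodic and of mean zero, the coherent state around $v$ is $\Upsilon_v=W_v\Omega$, where $W_v=\exp\sum_{k\geq1}(v_k\alpha_{-k}-v_{-k}\alpha_k)/\hbar k$ satisfies $W_v^*\alpha_kW_v=\alpha_k+v_k$.
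\end{definition}

\noindent In $\Upsilon_v$, the observable $\widehat v_0[g]$ has the law of $\int gv\frac{dx}{2\pi}+\hbar^{1/2}G[g]$, where $G[g]$ is a centered Gaussian of variance $\sum_{k\geq1}k|g_k|^2$. In both of our theorems $v$ is as above and is independent of $\eps_1,\eps_2$.

\subsection{Dispersionless Equation: Characteristics and Fronts}\label{SECfronts}
The characteristics of (\ref{BO}) at $\ebar=0$ define the circle map $X_t(y)=y+tv(y)$ of degree one. For $\ebar\neq0$ let $v(x,t;\ebar)$ be the classical solution of (\ref{BO}) with data $v$. For $\ebar=0$ and almost every $x$, put
\begin{equation}\label{signedsum}
v(x,t;0)=\sum_{y\in\R/2\pi\Z\,:\,X_t(y)=x}\operatorname{sgn}(X_t'(y))\,v(y).
\end{equation}
The shock region is the set of $x$ with more than one preimage. Fronts are its generic boundary points.

\begin{definition}\label{DEFfront}
A point $x_*\in\R/2\pi\Z$ is a front at time $t>0$ if it has exactly two preimages $y_*,y_1$ under $X_t$, and $X_t'(y_*)=0$, $X_t''(y_*)\neq0$, $X_t'(y_1)\neq0$. Put $\kappa=-\frac12v''(y_*)$. The front is leading if $\kappa>0$ and trailing if $\kappa<0$.
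\end{definition}

\noindent The shock region lies to the left of a leading front and to the right of a trailing front. Since $X_t$ has degree one, $X_t'(y_1)>0$.

\subsection{Statement of First Result: Quantum Fluctuations Follow Characteristics}\label{SECfirst}

\begin{theorem}\label{THM1}
Fix $t\in\R$ and a real trigonometric polynomial $g$. As $\eps_1,\eps_2\to0$ at any relative rate, in the state $\Upsilon_v$ the observable $\widehat v_t[g]$ converges in law to the constant $\int_0^{2\pi} g(x)v(x,t;0)\frac{dx}{2\pi}$, and
\begin{equation}\label{CLT}
\hbar^{-1/2}\Big(\widehat v_t[g]-\int_0^{2\pi}g(x)v(x,t;\ebar)\frac{dx}{2\pi}\Big)\longrightarrow G[g\circ X_t]\qquad\text{in law.}
\end{equation}
\end{theorem}

\noindent We prove Theorem [\ref{THM1}] in \S[\ref{SECmacro}]. It identifies, to first order and at all times, the evolution of $v+\hbar^{1/2}G$ selected by quantization: the field $G$ is pushed forward by $X_t$, whether or not $X_t$ is injective.

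\subsection{Statement of Second Result: Fronts are Airy$_\beta$ Processes of Quantized Charges}\label{SECsecond}

\begin{definition}\textnormal{[Ram\'irez-Rider-Vir\'ag \cite{RRV}]}
For $\beta>0$, the Airy$_\beta$ process $\mathfrak a_1>\mathfrak a_2>\cdots$ consists of the negatives of the Dirichlet eigenvalues of $-\partial_x^2+x+\frac{2}{\sqrt\beta}b'(x)$ on $[0,\infty)$, where $b'$ is white noise. The law of $\mathfrak a_1$ is the Tracy-Widom law of index $\beta$.
\end{definition}

\begin{theorem}\label{THM2}
Let $x_*$ be a front at time $t$. Put $q=\eps_1$ if it is leading and $q=\eps_2$ if it is trailing, and
\[
\beta=\frac{2q^2}{\hbar},\qquad \ell=t\,(\kappa q^2)^{1/3}
\]
with the real cube root. For real $f\in C_c^\infty(\R)$ consider the observable
\begin{equation}\label{charge}
\widehat Q[f]=\frac1{2\pi q}\int_\R f\Big(\frac{x-x_*}{\ell}\Big)\big(\widehat v(x,t)-v(y_1)\big)\,dx .
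\end{equation}
As $\eps_1,\eps_2\to0$ at any fixed ratio, in the state $\Upsilon_v$ we have
\begin{equation}\label{main}
\widehat Q[f]\longrightarrow\sum_{i=1}^\infty f(\mathfrak a_i)+\mathfrak g_f\qquad\text{in law,}
\end{equation}
with convergence of means. Here $(\mathfrak a_i)$ is the Airy$_\beta$ process and $\mathfrak g_f$ is an independent centered Gaussian of variance
\begin{equation}\label{vacuum}
\varsigma_f^2=\frac1{2\pi^2\beta}\int_0^\infty k\,\Big|\int_\R f(\xi)e^{-\ii k\xi}d\xi\Big|^2dk .
\end{equation}
\end{theorem}

\noindent We prove Theorem [\ref{THM2}] in \S[\ref{SECproof}]. The variance (\ref{vacuum}) is that of the vacuum fluctuations, which every coherent state has. Thus (\ref{main}) says that near $x_*$ the state at time $t$ is asymptotically a mixture of coherent states around the random classical profiles
\begin{equation}\label{picture}
v(y_1)+2\pi q\sum_{i=1}^\infty\delta_{x_*+\ell\mathfrak a_i}.
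\end{equation}
In (\ref{picture}) the size of the charges does not depend on $v$ or $t$, and the outermost charge has Tracy-Widom fluctuations. If $\nu=-\eps_2/\eps_1$, leading and trailing charges are in the ratio $1:-\nu$, and their indices are $\beta=2/\nu$ and $\beta=2\nu$.

\subsection{Outline}\label{SECoutline}
In \S[\ref{SEClax}] we express $\alpha_k(t)$ through the quantum Lax operator, and in \S[\ref{SECmacro}] we deduce Theorem [\ref{THM1}]. In \S[\ref{SECmodel}] we estimate a commuting family of operators $M(\zeta)$, the Nazarov-Sklyanin hierarchy around $2\cos x$ near the edge of its spectrum. The key step is in \S[\ref{SECcompare}]: at any front, the positive frequency part of the time-evolved field acts asymptotically as $M(\zeta)$. In \S[\ref{SECLaguerre}] we identify the statistics of $M(\zeta)$ by a second comparison, with the Laguerre $\beta$-ensemble. In \S[\ref{SECproof}] we prove Theorem [\ref{THM2}]. We illustrate it in \S[\ref{SECsin}] and comment on previous results in \S[\ref{SECcomments}].

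\section{Quantum Lax Operator and an Explicit Formula for the Field}\label{SEClax}

\noindent In this section we recall the quantum Lax operator of \cite{NaSk} and solve the Heisenberg equations with it.

\subsection{Quantum Lax Operator: Bounds and Spectrum}
Let $H_\bullet$ be the Hardy space with orthonormal basis $w^h=e^{\ii hx}$, $h\geq0$. Let $S$ be multiplication by $w$, let $Dw^h=hw^h$, and let $T_a$ be the Toeplitz operator with matrix $(a_{h-h'})$. Write $\psi\in\mathcal F\otimes H_\bullet$ as $\sum_h\psi(h)\otimes w^h$ and put $\iota\chi=\chi\otimes1$, so that $\iota^*\psi=\psi(0)$ and $SS^*=1-\iota\iota^*$. The total degree is $\cN=N+D$. A vector is \textit{smooth} if it lies in the domain of all powers of $\cN$, or of $N$ for vectors in $\mathcal F$.

\begin{definition}
The quantum Lax operator $L$ on $\mathcal F\otimes H_\bullet$ has matrix $L_{hh'}=\alpha_{h-h'}-\ebar h\mathbf 1_{h=h'}$. We put $L_v=L+T_v$.
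\end{definition}

\noindent The operator $L$ is symmetric on each finite-dimensional eigenspace of $\cN$, so $L$ and $L_v$ are self-adjoint. We use the standard fact that exponentials of fields with smooth test functions, such as $W_v$, preserve smooth vectors. Comparing matrices then gives $W_v^*LW_v=L_v$.

\begin{lemma}\label{LEMbounds}
\textnormal{(i)} In degree $n$ we have $\|L+\ebar D\|\leq2\hbar^{1/2}n$ and $\|L\iota\|=\|\iota^*L\|=(\hbar n)^{1/2}$.\\
\textnormal{(ii)} $\|(L+\ebar D)(\chi\otimes w^h)\|^2\leq\hbar\,(2\|N^{1/2}\chi\|^2+h^2\|\chi\|^2)$.\\
\textnormal{(iii)} $S^*L=(L-\ebar)S^*+S^*L\iota\iota^*$.\\
\textnormal{(iv)} The resolvents of $L_v$ preserve smooth vectors. For each $m$, $e^{-\ii tL_v}$ is bounded for the norm $\|(1+\delta\cN)^m\cdot\|$, uniformly in $\eps_1,\eps_2$, in $0<\delta\leq1$, and in bounded $t$. The same holds with $L$ replaced by $-\ebar D$ or by $0$.
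\end{lemma}

\begin{pf}{}
We have $\sum_{k\geq1}\|\alpha_k\chi\|^2=\hbar\|N^{1/2}\chi\|^2$ and $\|\alpha_{-k}\chi\|^2=\|\alpha_k\chi\|^2+\hbar k\|\chi\|^2$. This gives (ii) and the norm of $L\iota$. It also shows that in degree $n$ the strictly lower triangular part of $L$ sends $\psi$ to a vector of norm at most $\sum_h(\hbar(n-h))^{1/2}\|\psi(h)\|\leq\hbar^{1/2}n\|\psi\|$. The strictly upper triangular part is its adjoint, so (i) holds. For (iii), multiply $S^*LS=L-\ebar$ on the right by $S^*$. For (iv), conjugation by $e^{\ii s\cN}$ replaces $L_v$ by $L+T_{v(\cdot+s)}$, a norm-smooth family of bounded perturbations of $L$. By the resolvent identity and Duhamel's formula, all iterated commutators of $\cN$ with the resolvent and with $e^{-\ii tL_v}$ are bounded, the latter in terms of $v$ and $t$ only.
\end{pf}

\noindent Put $\theta=-\eps_1/\eps_2$. The Jack functions $P_\lambda$ with parameter $1/\theta$ in the power sums $p_k=V_k/\eps_1$ are an orthogonal basis of $\mathcal F$ indexed by partitions $\lambda$ \cite[VI.10]{Mac}. The next result is Theorem 2 of \cite{NaSk}, after rescaling and taking a Schur complement.

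\begin{theorem}\label{THMNS}\textnormal{[Nazarov-Sklyanin \cite{NaSk}]}
Let $u\in\C\setminus\R$. If $\lambda$ has at most $n$ rows, then
\begin{equation}\label{NS}
\iota^*(u-L)^{-1}\iota\,P_\lambda=\frac1{u+n\eps_1}\prod_{i=1}^n\Big(1+\frac{\eps_1}{u-x_i}\Big)P_\lambda,\qquad x_i=-\eps_2\lambda_i-\eps_1(i-1).
\end{equation}
\end{theorem}

\subsection{Explicit Formula for the Quantum Field}
The following is the quantum form of G\'erard's formula \cite{Ger}. The matrix $B$ in its proof is the classical second Lax matrix from \S2 of \cite{NaSk}.

\begin{proposition}\label{PROPexplicit}
Let $A=e^{-\ii t(L_v-\ebar/2)}S^*$. For $k\geq0$ and smooth $\chi\in\mathcal F$,
\begin{equation}\label{explicit}
W_v^*\alpha_k(t)W_v\,\chi=\iota^*A^kL_v\iota\chi .
\end{equation}
\end{proposition}

\begin{pf}{}
Let $B_{hh'}=\min(h,h')\alpha_{h-h'}-\frac{\ebar}2h^2\mathbf 1_{h=h'}$ and $\mathcal H=\widehat H/\hbar+B$. These preserve total degree, and we compute on vectors of finite degree. We claim that $[\mathcal H,L]=0$. By symmetry it suffices to consider entries with $m=h-h'\geq0$. From (\ref{Ham}) and the definition of $B$,
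\begin{align*}
[\widehat H/\hbar,\alpha_m]&=-\frac m2\sum_{j\in\Z}\alpha_{m-j}\alpha_j+\frac{\ebar}2m^2\alpha_m,\\
[B,L]_{hh'}&=\sum_{j\geq0}\min(j,m)\,\alpha_{m-j}\alpha_j-\frac{\ebar}2m^2\alpha_m
\end{align*}
for $m>0$, and both commutators vanish for $m=0$. For $m>0$ the factors $\alpha_{m-j}$ and $\alpha_j$ commute. In the second sum, extended by zero to $j<0$, the coefficients at $j$ and $m-j$ add up to $m$. So the two lines cancel.

Since $B_{h0}=0$ and $B_{h+1,h'+1}-B_{hh'}=(L-\ebar/2)_{hh'}$, we have $\mathcal H\iota=\iota\widehat H/\hbar$ and $S^*\mathcal H=(\mathcal H+L-\ebar/2)S^*$. By the claim, $e^{\ii t\mathcal H}S^*e^{-\ii t\mathcal H}=e^{-\ii t(L-\ebar/2)}S^*$. Now $\alpha_k=\iota^*S^{*k}L\iota$, so $\alpha_k(t)=\iota^*e^{\ii t\mathcal H}S^{*k}e^{-\ii t\mathcal H}L\iota$. This is (\ref{explicit}) for $v=0$. It extends to smooth $\chi$ by continuity, and conjugation by $W_v$ gives the general case.
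\end{pf}

\section{Toeplitz Operators and Fluctuations along Characteristics}\label{SECmacro}

\noindent In this section we evaluate (\ref{explicit}) at $\eps_1=\eps_2=0$ and prove Theorem [\ref{THM1}] by expanding around that case.

\subsection{Toeplitz Operators and the Signed Sum of Branches}
Call an operator on $H_\bullet$ \textit{smoothing} if its matrix entries decay faster than any power of $h+h'$. Let $\cT$ be the set of operators $T_a+K$ with $a$ smooth and $K$ smoothing, and call $a$ the symbol. The operator $T_{ab}-T_aT_b$ has entries $\sum_{j<0}a_{h-j}b_{j-h'}$ and so is smoothing. Hence $\cT$ is an algebra on which the symbol is multiplicative. By Lemma [\ref{LEMbounds}](iv) and the identity
\[
T_{e^{-\ii tv}}-e^{-\ii tT_v}=\ii\int_0^te^{-\ii(t-s)T_v}\big(T_vT_{e^{-\ii sv}}-T_{ve^{-\ii sv}}\big)ds,
\]
$e^{-\ii tT_v}$ is in $\cT$ with symbol $e^{-\ii tv}$, uniformly for bounded $t$. Thus $A_0=e^{-\ii tT_v}S^*$ has symbol $e^{-\ii X_t}$. With $\pi_0=1-SS^*$, the relation $S^*T_vS=T_v$ gives
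\begin{equation}\label{comm}
[S^*,T_v]=S^*T_v\pi_0,\qquad[A_0,T_v]=A_0T_v\pi_0 .
\end{equation}
The next lemma is known from the classical zero dispersion limit \cite{Gas,Ger2,Mae}. We include a short proof.

\begin{lemma}\label{LEMzero}
For $k\geq1$, the $k$-th Fourier coefficient of \textnormal{(\ref{signedsum})} equals
\begin{equation}\label{zero}
\langle A_0^kT_v1,1\rangle=\frac1{\ii k}\int_0^{2\pi}e^{-\ii kX_t(y)}v'(y)\frac{dy}{2\pi}.
\end{equation}
\end{lemma}

\begin{pf}{}
By (\ref{comm}), $\operatorname{Tr}[A_0^k,T_v]=k\langle A_0^kT_v1,1\rangle$. Since $A_0^k-T_{e^{-\ii kX_t}}$ is trace class, the Helton-Howe formula $\operatorname{Tr}[T_a,T_b]=\frac1{2\pi\ii}\int a\,db$ \cite{HH} gives (\ref{zero}). Integrating by parts turns the right side into $\int e^{-\ii kX_t}vX_t'\frac{dy}{2\pi}$. Now substitute $x=X_t(y)$.
\end{pf}

\subsection{Quantum Fluctuations Follow Characteristics} We now prove our first result.

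\begin{pf}{ of \textnormal{Theorem [\ref{THM1}]}}
Identify the Fock spaces for different $\hbar$ so that $\hbar^{-1/2}\alpha_j=\mathsf b_j$ is independent of $\hbar$. Then $L_v=T_v-\ebar D+\hbar^{1/2}\mathsf L$, where $\mathsf L=\sum_j\mathsf b_j\otimes T_{e^{\ii jx}}$. By the proof of Lemma [\ref{LEMbounds}](i), this series converges on the domain of $\cN$ and $\|\mathsf L\psi\|\leq2\|\cN\psi\|$. For $k\geq1$ the $k$-th Fourier coefficient of $v(x,t;\ebar)$ is
\[
v_k(t;\ebar)=\big\langle\big(e^{-\ii t(T_v-\ebar D-\ebar/2)}S^*\big)^kT_v1,1\big\rangle.
\]
This is G\'erard's formula \cite{Ger}, rescaled, if $\ebar\neq0$, and Lemma [\ref{LEMzero}] if $\ebar=0$. Let $\chi$ have finite degree. Expand each exponential in (\ref{explicit}) by Duhamel's formula and use Lemma [\ref{LEMbounds}](iv). This gives $v_k(t;\ebar)=v_k(t;0)+O(\ebar)$ and
\[
W_v^*\alpha_k(t)W_v\chi=v_k(t;\ebar)\chi+\hbar^{1/2}\sum_jd_{kj}\mathsf b_j\chi+O(\hbar+\hbar^{1/2}|\ebar|),
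\]
where $d_{kj}$ is the derivative of the left side of (\ref{zero}) with respect to $v$ in the direction $e^{\ii jy}$. The derivative of the right side of (\ref{zero}) in a direction $\phi$ is
\[
\frac1{\ii k}\int e^{-\ii kX_t}(\phi'-\ii kt\phi v')\frac{dy}{2\pi}=\int e^{-\ii kX_t}\phi\,\frac{dy}{2\pi}.
\]
So $d_{kj}=(e^{-\ii kX_t})_{-j}$. The adjoint of (\ref{explicit}) gives the same expansion for $k\leq-1$. Therefore the left side of (\ref{CLT}), conjugated by $W_v$, converges on vectors of finite degree to $\sum_j(g\circ X_t)_{-j}\mathsf b_j$. These vectors are a core for the limit, so the convergence holds in the strong resolvent sense \cite[VIII.1]{Kato}. Hence the spectral measures at $\Omega$ converge. This proves (\ref{CLT}), and the first assertion follows.
\end{pf}

\section{Edge Estimates for the Hierarchy around Sinusoidal Data}\label{SECmodel}

\noindent In this section we define the operators $M(\zeta)$. From here through \S[\ref{SECproof}] we fix $\beta=2\theta$ and take
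\begin{equation}\label{scaling}
\eps_1=\delta^3,\qquad\eps_2=-\delta^3/\theta,\qquad\delta\to0.
\end{equation}
The variable $\zeta$ ranges over a fixed bounded subset of $\C\setminus\R$. We put
\[
\Lambda=1+\delta\cN,\qquad\nabla=S^*-1,\qquad\Delta=2-S-S^*,\qquad\Theta=\delta^2\zeta-L .
\]

\subsection{Slow Vectors and Boundary Vectors}
Let $\|\psi\|_m=\|\Lambda^m\psi\|$, and $\|\chi\|_m=\|\iota\chi\|_m$ for $\chi\in\mathcal F$. The symbol $\lesssim$ allows a factor $C|\im\zeta|^{-C}$ with $C$ independent of $\delta$ and $\zeta$.

\begin{definition}
For a family of vectors $\psi$ depending on $\delta$ and $\zeta$, we write
\begin{itemize}
\item $\psi=O_0(\delta^s)$ if $\|\psi\|\lesssim\delta^s$,
\item $\psi=O(\delta^s)$ if $\|\psi\|_m\lesssim\delta^s$ for each $m$,
\item $\psi=\Ob(\delta^s)$ if $(1+D)^j\psi=O(\delta^s)$ for each $j$.
\end{itemize}
We call $\psi$ slow of order $p$ if $\nabla^j\psi=O(\delta^{j-1/2})$ for $0\leq j\leq p$.
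\end{definition}

\noindent Slow vectors vary on the scale $h\sim1/\delta$, while $\Ob$ describes vectors concentrated near $h=0$. Our statements in this notation are linear estimates: each norm of the output is bounded by finitely many norms of the input. Operators in $\cT$ preserve the classes $O$ and $\Ob$. We have
\begin{equation}\label{interp}
\|\psi(h)\|_m^2\leq2\|\psi\|_m\|\nabla\psi\|_m,\qquad\|\nabla\psi\|_m^2\leq4\|\psi\|_m\|\nabla^2\psi\|_m .
\end{equation}
The first inequality follows by applying $\|\psi(h)\|^2=\|S^{*h}\psi\|^2-\|S^{*(h+1)}\psi\|^2$ to $(1+\delta N)^m\psi$. The second is the Kallman-Rota inequality \cite{KR} for generators of contraction semigroups. It applies to $\nabla$ because $S^*$ is a contraction for $\|\cdot\|_m$.

\begin{lemma}\label{LEML}
\textnormal{(i)} If $\psi=O(1)$, then $L\psi=O(\delta^2)$ and $\iota^*L\psi=O(\delta^{5/2})$.\\
\textnormal{(ii)} If $\psi=\Ob(1)$, then $L\psi=O(\delta^{5/2})$.\\
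\textnormal{(iii)} If $\psi$ is slow of order $1$, then so are $\delta^{-2}L\psi$ and $\delta^{-2}\Theta\psi$.
\end{lemma}

\begin{pf}{}
The operator $L$ commutes with $\Lambda$, $\hbar^{1/2}+|\ebar|\leq C\delta^3$, and $\cN\leq\Lambda/\delta$. So (i) follows from Lemma [\ref{LEMbounds}](i), and (ii) follows by summing the square root of Lemma [\ref{LEMbounds}](ii) over $h$. For (iii), Lemma [\ref{LEMbounds}](iii) gives $\nabla L\psi=L\nabla\psi-\ebar S^*\psi+S^*L\iota\psi(0)$. By (\ref{interp}), $\iota\psi(0)=\Ob(1)$, so all three terms are $O(\delta^{5/2})$.
\end{pf}

\subsection{The Resolvent at the Edge of the Spectrum}
For $v_\star=2\cos x$ we have $T_{v_\star}=S+S^*$. Put
\begin{equation}\label{defM}
R=(2+\delta^2\zeta-L_{v_\star})^{-1}=(\Theta+\Delta)^{-1},\qquad M=M(\zeta)=\delta^{-1}(\iota^*R\iota-1).
\end{equation}
By Theorem [\ref{THMNS}] the bounded operators $M(\zeta)$ commute with each other, and $M(\zeta)^*=M(\bar\zeta)$.

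\begin{proposition}\label{PROPmodel}
If $\chi=O(1)$, then $M\chi=O(1)$, the vector $\psi=R\iota\chi$ is slow of order $3$, and
\begin{equation}\label{modeleq}
\nabla^2\psi=\Theta\psi+O(\delta^{5/2}),\qquad\psi(0)=\chi+\delta M\chi,\qquad(\nabla\psi)(0)=\delta M\chi+O(\delta^2).
\end{equation}
\end{proposition}

\begin{pf}{}
We first show that $\|Rg\|_m\lesssim\delta^{-2}\|g\|_m$ for smooth $g$. Put $\varphi_m=\Lambda^mRg$ and $\varrho_m=\|(\Theta+\Delta)\varphi_m\|$. These are finite by Lemma [\ref{LEMbounds}](iv), and $\delta^2\|\varphi_m\|\lesssim\varrho_m$ by self-adjointness. We have
\[
[\Delta,\Lambda^m]=S\big((\Lambda+\delta)^m-\Lambda^m\big)+S^*\big((\Lambda-\delta)^m-\Lambda^m\big),
\]
whose term linear in $\delta$ is $m\delta(S-S^*)\Lambda^{m-1}$. Also $\|(S-S^*)\varphi\|^2\leq4\langle\Delta\varphi,\varphi\rangle$. So for $m\geq1$,
\[
\varrho_m\lesssim\|g\|_m+\delta\langle\Delta\varphi_{m-1},\varphi_{m-1}\rangle^{1/2}+\delta^2\|\varphi_{m-1}\|.
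\]
Write $\Delta=(\Theta+\Delta)-\Theta$ and use $\|\Theta\varphi_{m-1}\|\lesssim\delta^2\|\varphi_m\|$. This gives $\delta^2\langle\Delta\varphi_{m-1},\varphi_{m-1}\rangle\lesssim\varrho_{m-1}^2+\varrho_m\varrho_{m-1}$. By Young's inequality $\varrho_m\lesssim\|g\|_m+\varrho_{m-1}$, and the bound follows by induction from $\varrho_0=\|g\|$.

Let $\tau$ be the root of $\tau+\tau^{-1}=2+\delta^2\zeta$ with $|\tau|<1$. Then $\tau=1-\delta\sqrt\zeta+O(\delta^2)$ with $\re\sqrt\zeta>0$, and taking imaginary parts gives $1-|\tau|\geq c\delta|\im\zeta|$. Hence $\psi^0=\chi\otimes\sum_h\tau^{h+1}w^h$ is $O(\delta^{-1/2})$. It solves $(\delta^2\zeta+\Delta)\psi^0=\iota\chi$, so $\psi=\psi^0+RL\psi^0=O(\delta^{-1/2})$.

Applying $S^*$ and $\iota^*$ to $(\Theta+\Delta)\psi=\iota\chi$ gives
\[
\nabla^2\psi=S^*\Theta\psi,\qquad\psi(0)-\chi=(\nabla\psi)(0)-(\Theta\psi)(0).
\]
By the first equation and (\ref{interp}), $\psi$ is slow of order $2$. By Lemma [\ref{LEML}](iii), $\nabla\Theta\psi=O(\delta^{5/2})$. So $\psi$ is slow of order $3$ and the first relation in (\ref{modeleq}) holds. Finally (\ref{interp}) gives $(\nabla\psi)(0)=O(\delta)$ and $(\Theta\psi)(0)=O(\delta^2)$. Since $\psi(0)-\chi=\delta M\chi$ by definition, the remaining claims follow.
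\end{pf}

\section{Comparison of the Field at a Front with the Hierarchy}\label{SECcompare}

\noindent In this section we show that the time-evolved field at a front acts as $M(\zeta)$.

\subsection{Normalization of the Front}\label{SECnormal}
Three symmetries preserve the statement of Theorem [\ref{THM2}]. The antiunitary map that fixes $\Omega$ and sends each $\alpha_k$ to $-\alpha_k$ replaces $(\eps_1,\eps_2)$ by $(-\eps_2,-\eps_1)$, $v(x)$ by $-v(-x)$, and $\widehat v(x,t)$ by $-\widehat v(-x,t)$. It turns trailing fronts into leading fronts. Dividing $\widehat v,v,\eps_1,\eps_2$ by $\kappa>0$ and multiplying $t$ by $\kappa$ makes $\kappa=1$. A translation makes $y_*=0$. So we assume (\ref{scaling}) and
\[
x_*=tv(0),\qquad X_t(y)=x_*-ty^2+O(y^3),\qquad q=\delta^3,\qquad\ell=t\delta^2.
\]
For $\im\zeta>0$ put $z=e^{\ii(x_*+\ell\zeta)}$, $z_*=e^{\ii x_*}$, and
\[
\cP=\frac{\ii}{t}(1-zA),\qquad\cP_0=\frac{\ii}t(1-z_*A_0),\qquad\cR=\iota^*\cP^{-1}.
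\]
The operator $\cP_0\in\cT$ has symbol $\frac{\ii}{t}(1-e^{-\ii(X_t-x_*)})=y^2+O(y^3)$. By (\ref{explicit}), on smooth vectors
\begin{equation}\label{defV}
\cV(\zeta):=\frac t{\ii}\sum_{k\geq1}z^k\,W_v^*\alpha_k(t)W_v=\cR L_v\iota .
\end{equation}

\begin{proposition}\label{PROPcompare}
There is a constant $c_0$ with $2\re(\ii c_0/t)=v(y_1)$ such that for $\chi=O(1)$,
\begin{equation}\label{compare}
\cV(\zeta)\chi=c_0\chi+\delta M(\zeta)\chi+O_0(\delta^{3/2}).
\end{equation}
\end{proposition}

\noindent We prove this in \S[\ref{SECcompareproof}] by inverting $\cP$ approximately. Errors are controlled by the bound
\begin{equation}\label{stable}
\|\cR\|\lesssim\delta^{-1}.
\end{equation}
Indeed, if $\varphi-zA\varphi=g$, then $\|\varphi-g\|^2=|z|^2(\|\varphi\|^2-\|\varphi(0)\|^2)$, and so $|z|^2\|\varphi(0)\|^2\leq2\|\varphi\|\|g\|\leq2\|g\|^2/(1-|z|)$.

\subsection{Action of $\cP$ on Slow Vectors and Boundary Vectors}
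Let $\cS\subset H_\bullet$ be the space of rapidly decreasing sequences and let $\mathbf e=(1,1,1,\ldots)$. Operators in $\cT$ act through their matrices on sequences of polynomial growth. In this subsection $\equiv$ denotes equality up to $\Ob(\delta^2)+O(\delta^{5/2})$.

\begin{lemma}\label{LEMP}
\textnormal{(i)} If $\varphi=\Ob(1)$, then $\cP\varphi\equiv\cP_0\varphi$.\\
\textnormal{(ii)} We have $\cP_0\mathbf e\in\cS$, and there is $b_*\in\cS$, depending only on $\cP_0$, such that for $\chi=O(1)$,
\[
\cP R\iota\chi\equiv\chi\otimes\cP_0\mathbf e+\delta M\chi\otimes b_* .
\]
\end{lemma}

\begin{pf}{}
Let $U_s=e^{-\ii sT_v}$. Duhamel's formula applied twice, with Lemmas [\ref{LEMbounds}](iv) and [\ref{LEML}](i), gives for any $\varphi=O(\delta^{-1/2})$
\[
e^{-\ii tL_v}\varphi=U_t\varphi-\ii\int_0^tU_{t-s}LU_s\varphi\,ds+O(\delta^{7/2}).
\]
Since $ze^{\ii t\ebar/2}=z_*(1+\ii t\delta^2\zeta)+O(\delta^3)$, it follows that
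\begin{equation}\label{duhamel}
\cP\varphi\equiv\cP_0\varphi+\delta^2\zeta\,z_*A_0\varphi-\frac{z_*}t\int_0^tU_{t-s}LU_sS^*\varphi\,ds .
\end{equation}
Part (i) follows from (\ref{duhamel}) and Lemma [\ref{LEML}](ii).

An element $\mathcal O\in\cT$ with symbol $a$ has the form $a(0)+T_{\tilde a}\nabla+K$ with $\tilde a$ smooth and $K$ smoothing. If $\varphi$ is slow of order $1$, then $\varphi(h)=O(1)$ uniformly in $h$ by (\ref{interp}), and so
\begin{equation}\label{taylor1}
\mathcal O\varphi=a(0)\varphi+\Ob(1)+O(\delta^{1/2}).
\end{equation}
Let $\psi=R\iota\chi$. By (\ref{taylor1}), $\delta^2\zeta z_*A_0\psi\equiv\delta^2\zeta\psi$. By (\ref{taylor1}) and Lemma [\ref{LEML}](i),(ii), $LU_sS^*\psi=e^{-\ii sv(0)}L\psi+O(\delta^{5/2})$. By (\ref{taylor1}) and Lemma [\ref{LEML}](iii), $U_{t-s}L\psi\equiv e^{-\ii(t-s)v(0)}L\psi$. As $z_*=e^{\ii tv(0)}$, formula (\ref{duhamel}) becomes
\begin{equation}\label{Pslow}
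\cP\psi\equiv\cP_0\psi+\Theta\psi .
\end{equation}
The symbol of $\cP_0$ is $y^2+O(y^3)$ and that of $\nabla$ is $e^{-\ii y}-1$. Hence, with new $\tilde a$ and $K$,
\begin{equation}\label{P0}
\cP_0=-\nabla^2+T_{\tilde a}\nabla^3+K .
\end{equation}
In particular $\cP_0\mathbf e=K\mathbf e\in\cS$. Since $\psi$ is slow of order $3$, (\ref{interp}) gives $\psi(h)=\psi(0)+h(\nabla\psi)(0)+h^2O(\delta^2)$ uniformly in $h$. Therefore
\[
\cP_0\psi\equiv-\nabla^2\psi+\psi(0)\otimes K\mathbf e+(\nabla\psi)(0)\otimes KD\mathbf e .
\]
Insert this in (\ref{Pslow}) and use (\ref{modeleq}). We obtain (ii) with $b_*=K(1+D)\mathbf e$.
\end{pf}

\subsection{The Boundary Layer}
The next lemma is where we use that $x_*$ has only one preimage besides $y_*$.

\begin{lemma}\label{LEMlayer}
The map $\cP_0:\C\mathbf e\oplus\cS\to\cS$ is bijective with continuous inverse.
\end{lemma}

\begin{pf}{}
Let $a$ be the symbol of $\cP_0$, and put $w=e^{\ii y}$, $w_1=e^{\ii y_1}$. Then
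\[
\frac{a(y)}{(1-w_1\bar w)|1-w|^2}=\frac{\ii}{t}\cdot\frac{\sin\frac12(X_t(y)-x_*)}{|1-w|^2\sin\frac12(y-y_1)}\cdot e^{-\frac{\ii}2(tv(y)-x_*+y_1)}.
\]
By Definition [\ref{DEFfront}] the middle factor is smooth, periodic, real and nowhere zero. So the right side has a smooth periodic logarithm. Splitting the logarithm into negative and nonnegative frequencies factors the right side as $a_-a_+$, and
\[
T_a=(1-w_1S^*)(1-S^*)\,T_{a_-}T_{a_+}\,(1-S).
\]
The factor $1-S$ is an isomorphism from $\C\mathbf e\oplus\cS$ to $\cS$, inverted by partial sums. The operators $T_{a_\pm}$ are automorphisms of $\cS$ with inverses $T_{1/a_\pm}$. For $|\omega|=1$, $1-\omega S^*$ is an automorphism of $\cS$ with inverse $\sum_j\omega^jS^{*j}$. Thus $T_a:\C\mathbf e\oplus\cS\to\cS$ is an isomorphism, and $T_a^{-1}$ extends to a bounded map from $\mathcal B=\{b:\sum_h(1+h)^2|b(h)|<\infty\}$ to bounded sequences. Since $\cP_0-T_a$ is smoothing, $\cP_0T_a^{-1}-1$ maps $\mathcal B$ continuously to $\cS$ and is compact on $\mathcal B$. By the Fredholm alternative, the kernel $\mathcal K$ of $\cP_0$ in $\C\mathbf e\oplus\cS$ is finite-dimensional, and it suffices to show that $\mathcal K=0$.

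First we show that $\varphi(0)=0$ for all $\varphi\in\mathcal K$. Let $\varphi_n=\rho(D/n)\varphi$, where $\rho\in C_c^\infty(\R)$ equals $1$ near $0$. Then $\|\varphi_n\|\leq Cn^{1/2}$. By (\ref{P0}), $\|\cP_0\varphi_n\|=\|\cP_0(\varphi_n-\varphi)\|\leq Cn^{-3/2}$. Since $z_*A_0=1+\ii t\cP_0$,
\[
|\varphi(0)|^2=\|\varphi_n\|^2-\|z_*A_0\varphi_n\|^2\leq2t\|\varphi_n\|\|\cP_0\varphi_n\|\longrightarrow0 .
\]
The operator $T_v$ preserves $\C\mathbf e\oplus\cS$, so by (\ref{comm}) it now preserves $\mathcal K$. If $\mathcal K\neq0$, choose $\varphi\in\mathcal K\setminus\{0\}$ with $T_v\varphi=c\varphi$. By (\ref{comm}), $T_vS^*\varphi=cS^*\varphi$. As $T_v$ is bounded on bounded sequences, $\varphi=z_*A_0\varphi=z_*e^{-\ii tc}S^*\varphi$. Together with $\varphi(0)=0$ this forces $\varphi=0$, a contradiction.
\end{pf}

\subsection{The Field at a Front Acts as the Hierarchy}\label{SECcompareproof} We now combine the two lemmas.

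\begin{pf}{ of \textnormal{Proposition [\ref{PROPcompare}]}}
For $b\in\cS$, use Lemma [\ref{LEMlayer}] to write $b=\cP_0(\gamma(b)\mathbf e+\varphi_b)$ with $\varphi_b\in\cS$, and put $\gamma_0(b)=\gamma(b)+\varphi_b(0)$. Let $\Psi=\gamma(b)R\iota\chi+\chi\otimes\varphi_b$. By Lemma [\ref{LEMP}] and (\ref{modeleq}),
\[
\cP\Psi\equiv\chi\otimes b+\delta\gamma(b)M\chi\otimes b_*,\qquad\iota^*\Psi=\gamma_0(b)\chi+\delta\gamma(b)M\chi .
\]
Apply $\cR$ to the first relation and use (\ref{stable}):
\begin{equation}\label{boot}
\cR(\chi\otimes b)=\gamma_0(b)\chi+\delta\gamma(b)\big(M\chi-\cR(M\chi\otimes b_*)\big)+\cR\Ob(\delta^2)+O_0(\delta^{3/2}).
\end{equation}
We use (\ref{boot}) three times. First, with (\ref{stable}) it gives $\|\cR(\chi\otimes b)\|\lesssim\|\chi\|_m\|(1+D)^mb\|$ for some fixed $m$. Taking $b=w^h$ and summing over $h$ shows that $\cR\Ob(1)=O_0(1)$. Second, (\ref{boot}) now gives $\cR(\chi\otimes b)=\gamma_0(b)\chi+O_0(\delta)$. Third, we apply this to $M\chi\otimes b_*$ and insert the result in (\ref{boot}). We have $L_v\iota\chi=\chi\otimes T_v1+O(\delta^{5/2})$ by Lemma [\ref{LEML}](ii), so (\ref{defV}) gives
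\begin{equation}\label{withc1}
\cV(\zeta)\chi=c_0\chi+c_1\delta M\chi+O_0(\delta^{3/2})
\end{equation}
with $c_0=\gamma_0(T_v1)$ and $c_1=\gamma(T_v1)(1-\gamma_0(b_*))$.

The constants $c_0,c_1$ depend only on $v$ and $t$. To find them, note that the proof of (\ref{withc1}) also applies when $L$ and $\ebar$ are replaced by $0$. Then $M=(\tau-1)/\delta=-\sqrt\zeta+O(\delta)$. By Lemma [\ref{LEMzero}], $2\re(\ii\cV/t)$ becomes the Poisson integral at $z$ of the mean-zero function $v(x,t;0)$. For $x$ slightly less than $x_*$, the two preimages near $0$ are $\pm((x_*-x)/t)^{1/2}+O(|x-x_*|)$, and $v'(0)=-1/t$. So (\ref{signedsum}) gives
\[
v(x,t;0)=v(y_1)+2t^{-3/2}(x_*-x)_+^{1/2}+O(|x-x_*|)\qquad\text{as }x\to x_*.
\]
The Poisson integral of $(-\xi)_+^{1/2}$ in the upper half-plane is $\im\sqrt\zeta$. Hence, for each fixed $\zeta$,
\[
2\re(\ii c_0/t)+\frac{2\delta}t\im(c_1\sqrt\zeta)=v(y_1)+\frac{2\delta}t\im\sqrt\zeta+o(\delta).
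\]
It follows that $2\re(\ii c_0/t)=v(y_1)$ and $c_1=1$.
\end{pf}

\section{Comparison of the Hierarchy with Laguerre Ensembles}\label{SECLaguerre}

\noindent In this section we identify the statistics of $M(\zeta)$ for every $\beta>0$.

\subsection{Linear Statistics and the Airy$_\beta$ Process}
Fix a real $f\in C_c^\infty(\R)$ and an extension $\tilde f\in C_c^\infty(\C)$ such that $\bar\partial\tilde f$ vanishes to infinite order on $\R$. For $F$ holomorphic in the upper half-plane with $\|F(\zeta)\|\lesssim1$, define the Helffer-Sj\"ostrand integral
\[
I[F]=-\frac1\pi\int_{\im\zeta>0}\bar\partial\tilde f(\zeta)F(\zeta)\,d^2\zeta .
\]
By Stokes' theorem $I[F]=\frac{\ii}{2\pi}\int f(\xi)F(\xi+\ii0)d\xi$. In particular $2\re I[(\zeta-\xi)^{-1}]=f(\xi)$ for real $\xi$, and $\re I[1]=0$. Put
\begin{equation}\label{YZ}
Y=I[M],\qquad Z=Y+Y^* .
\end{equation}
Then $Y$ is normal. By Proposition [\ref{PROPmodel}], $Y$ and $Y^*$ preserve the class $O(1)$, which contains $\Omega$.

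\begin{proposition}\label{PROPAiry}
For each $j\geq0$, $\langle Z^j\Omega,\Omega\rangle\to\E\big[(\sum_if(\mathfrak a_i))^j\big]$ as $\delta\to0$.
\end{proposition}

\noindent We use the following facts, which are in Theorem 1.4 and \S3 of \cite{RRV}.

\begin{theorem}\label{THMRRV}\textnormal{[Ram\'irez-Rider-Vir\'ag \cite{RRV}]}
Let $\beta>0$ and let $\mu_1>\cdots>\mu_n>0$ have density proportional to $\prod_{i<j}(\mu_i-\mu_j)^\beta\prod_i\mu_i^{\beta/2-1}e^{-\beta\mu_i/2}$. As $n\to\infty$, the points $2^{-4/3}n^{-1/3}(\mu_i-4n)$ converge to $(\mathfrak a_i)$ in finite-dimensional distributions. The number of $\mathfrak a_i$ above any given level is dominated by a geometric random variable.
\end{theorem}

\noindent In particular $\sum_if(\mathfrak a_i)$ has a finite exponential moment.

\subsection{Coherent States around Poisson Kernels}\label{SECPoisson}
Fix $n\geq1$ and define $r\in(0,1)$, $\eta$, $\sigma$ by
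\[
n\delta^3=\frac{(1-r)^3}{r(1+r)},\qquad\eta=\frac{1-r}{\sqrt r},\qquad\sigma=\frac\delta\eta .
\]
As $\delta\to0$ we have $r\to1$, $\eta\to0$ and $\sigma\to(2n)^{-1/3}$. We let $\delta\to0$ first and $n\to\infty$ afterwards, so we may assume that $\sigma\leq1$, $n\sigma^3\leq1$ and $n\eta\leq\sigma$. Implied constants are independent of $n$ unless marked otherwise.

Let $v^{(r)}$ have Fourier coefficients $n\delta^3r^{|k|}$ for $k\neq0$, and put $L'=L_{v^{(r)}}+n\delta^3$. The inverse of the matrix $(r^{|h-h'|})$ is $(1-r^2)^{-1}$ times the tridiagonal matrix with diagonal $1,1+r^2,1+r^2,\ldots$ and off-diagonal entries $-r$. Therefore
\begin{equation}\label{Lprime}
L'=L+\eta^4(\eta^2+\Delta_r)^{-1},\qquad\Delta_r=\Delta-r\iota\iota^* .
\end{equation}
With $u=\eta^2+\delta^2\zeta$, define
\[
\cG=\iota^*L'(u-L')^{-1},\qquad M'=\delta^{-1}(1+\sigma^2\zeta)\,\cG\iota-\sigma^{-1},\qquad Z'=I[M']+I[M']^* .
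\]
By Theorem [\ref{THMNS}], $M'$ and $Z'$ are diagonal in the basis $W_{v^{(r)}}^*P_\lambda$. Let $E$ be the projection onto the span of the basis vectors with at most $n$ rows. On these, $\cG\iota$ has eigenvalue
\begin{equation}\label{eigen}
\prod_{i=1}^n\Big(1+\frac\delta{\zeta-\xi_i}\Big)-1,\qquad\xi_i=\frac{x_i+n\delta^3-\eta^2}{\delta^2}.
\end{equation}
This eigenvalue is $\int c\,(u-c)^{-1}d\tau_\lambda(c)$ for a spectral measure $\tau_\lambda$ of $L'$. By (\ref{NS}), $\tau_\lambda$ is supported in $[0,\infty)$ and has mean $n\delta^3$. Also $c^2|u-c|^{-2}=-\im(uc/(u-c))/\im u$ for real $c$. These two facts give
\begin{equation}\label{Gbounds}
\|E(M'+\sigma^{-1})\|\lesssim n,\qquad\cG\cG^*=-\frac{\eta^2}{\delta}\,\frac{\im M'}{\im\zeta}.
\end{equation}

\begin{lemma}\label{LEMLaguerre}
We have $E\Omega=\Omega$. As $\delta\to0$ and then $n\to\infty$, the law of $Z'$ in the state $\Omega$ converges to that of $\sum_if(\mathfrak a_i)$.
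\end{lemma}

\begin{pf}{}
The state $\Upsilon_{v^{(r)}}$ is proportional to $\exp(\theta\sum_knr^kp_k/k)$. By the Cauchy identity and the evaluation formulas for Jack functions \cite[VI.10]{Mac}, it is supported on $\lambda$ with at most $n$ rows, and its squared normalized coefficients are proportional to $r^{2|\lambda|}P_\lambda(1^n)^2/\|P_\lambda\|^2$. With $l_i=\lambda_i+\theta(n-i)$, this is a constant times
\[
r^{2|\lambda|}\prod_{i<j\leq n}\frac{\Gamma(l_i-l_j+1)\Gamma(l_i-l_j+\theta)}{\Gamma(l_i-l_j)\Gamma(l_i-l_j+1-\theta)}\prod_{i\leq n}\frac{\Gamma(l_i+\theta)}{\Gamma(l_i+1)}.
\]
By Stirling's formula and convergence of Riemann sums, as $r\to1$ the variables $(1-r^2)\lambda_i/\theta$ converge in law to the $\mu_i$ of Theorem [\ref{THMRRV}]. Since $1-r^2\sim2\eta$, the $\xi_i$ converge in law to $2^{-4/3}n^{-1/3}(\mu_i-4n)$. By (\ref{eigen}), $Z'$ has eigenvalue $\sum_{i\leq n}(1+\sigma^2\xi_i)f(\xi_i)$ up to an error at most $C_n\delta$. Now apply Theorem [\ref{THMRRV}].
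\end{pf}

\subsection{Comparison of the Two Hierarchies}

\begin{lemma}\label{LEMsecond}
If $\chi=O(1)$, then $|\langle(M'-M)\chi,e^{-\ii sZ'}\Omega\rangle|\lesssim\sigma$ uniformly in $s\in\R$.
\end{lemma}

\begin{pf}{}
Put $\psi=R\iota\chi$, $\varphi=(1+\eta^{-2}\Delta_r)\psi$, and
\[
\chi^\flat=\chi-r\psi(0)=\eta(1-\sigma M)\chi+O(\eta^2).
\]
Then $\Delta_r\psi=\iota\chi^\flat-\Theta\psi$. By (\ref{Lprime}), $L'\varphi=L\varphi+\eta^2\psi$, so
\[
(u-L')\varphi=\Theta\varphi+\Delta_r\psi=(1+\sigma^2\zeta)\iota\chi^\flat-g,\qquad g=\eta^{-2}(L\iota\chi^\flat+\Theta^2\psi).
\]
Applying $\cG$ gives the exact identity
\begin{equation}\label{exact}
\delta(M'+\sigma^{-1})\chi^\flat=\eta^2\psi(0)+\iota^*L\varphi+\cG g .
\end{equation}
Since $\iota^*L\iota=0$, Lemma [\ref{LEML}] gives $\iota^*L\varphi=\iota^*L(\psi-\eta^{-2}\Theta\psi)=O(\delta^2)$ and $g=O(\sigma\delta^{3/2})$. Let $\omega=(1+|M'|)^{1/2}$, a diagonal operator. By (\ref{Gbounds}), $\|\omega^{-1}\cG\|\lesssim\eta\delta^{-1/2}$. Divide (\ref{exact}) by $\delta\eta$, apply $E$, and use the first bound in (\ref{Gbounds}) with $n\eta\leq\sigma$. We get
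\[
E(M'+\sigma^{-1})(1-\sigma M)\chi=\sigma^{-1}E\chi+\omega\,O_0(\sigma),
\]
that is, $EM'(1-\sigma M)\chi=EM\chi+\omega\,O_0(\sigma)$. Replace $\chi$ by $\sum_{j=0}^3(\sigma M)^j\chi$. Since $\sigma^4\|EM'\|\lesssim\sigma$, this yields
\begin{equation}\label{weighted}
E(M'-M)\chi=\omega\,O_0(\sigma).
\end{equation}
For $\chi=\Omega$, (\ref{weighted}) gives $\|\omega^{-1}M'\Omega\|\lesssim1$. As $\omega\leq1+\omega^{-1}|M'|$, it follows that $\|\omega\Omega\|\lesssim1$. Now pair (\ref{weighted}) with $e^{-\ii sZ'}\Omega$ and use that $Z'$ commutes with $E$ and $\omega$.
\end{pf}

\begin{pf}{ of \textnormal{Proposition [\ref{PROPAiry}]}}
Let $F_j(s)=\langle e^{\ii sZ'}Z^j\Omega,\Omega\rangle$. Each $F_j$ is bounded uniformly in $s,\delta,n$. Integrating Lemma [\ref{LEMsecond}] over $\zeta$ in both half-planes gives $F_j'=\ii F_{j+1}+O(\sigma)$. By iteration, for each $p$ and $|s|\leq1$,
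\[
\langle e^{\ii sZ'}\Omega,\Omega\rangle=\sum_{j<p}\frac{(\ii s)^j}{j!}\langle Z^j\Omega,\Omega\rangle+O(|s|^p)+O(\sigma).
\]
The numbers $\langle Z^j\Omega,\Omega\rangle$ are bounded in $\delta$ and do not depend on $n$. Take any sequence $\delta\to0$ along which they all converge, with limits $m_j$, and then let $n\to\infty$. By Lemma [\ref{LEMLaguerre}],
\[
\E\big[e^{\ii s\sum_if(\mathfrak a_i)}\big]=\sum_{j<p}\frac{(\ii s)^j}{j!}m_j+O(|s|^p)
\]
for every $p$. So $m_j$ is the $j$-th moment of $\sum_if(\mathfrak a_i)$, whatever the sequence.
\end{pf}

\section{Fronts are Airy$_\beta$ Processes of Quantized Charges}\label{SECproof}

\noindent It remains to pass from the positive frequency part of the field to the whole field. The commutation relations supply the Gaussian term.

\begin{pf}{ of \textnormal{Theorem [\ref{THM2}]}}
Normalize as in \S[\ref{SECnormal}] and let $f^\ell$ be the $2\pi$-periodization of $f((x-x_*)/\ell)$. On smooth vectors define $\Xi=\delta^{-1}I[\cV-c_0]$. By (\ref{defV}) and Stokes' theorem,
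\[
\Xi=\frac1{\eps_1}\Big(\sum_{k\geq1}f^\ell_{-k}\,W_v^*\alpha_k(t)W_v-\frac{\ii c_0}tf^\ell_0\Big).
\]
Since $2\re(\ii c_0/t)=v(y_1)$, the operator $\Phi=W_v^*\widehat Q[f]W_v$ equals $\Xi+\Xi^*$ on smooth vectors. We need its law in the state $\Omega$. The commutator
\[
\varsigma^2:=[\Xi,\Xi^*]=\frac2\beta\sum_{k\geq1}k|f^\ell_k|^2
\]
is a Riemann sum converging to (\ref{vacuum}). The group $e^{\ii s\Phi}$ preserves smooth vectors, and on them $e^{\ii s\Phi}\Xi^*=(\Xi^*+\ii s\varsigma^2)e^{\ii s\Phi}$. With $Y$ from (\ref{YZ}), put
\[
F_{jk}(s)=e^{s^2\varsigma^2/2}\langle e^{\ii s\Phi}Y^j\Omega,Y^k\Omega\rangle .
\]
Each $F_{jk}$ is bounded for $|s|\leq1$ uniformly in $\delta$, and
\[
F_{jk}'(s)=\ii e^{s^2\varsigma^2/2}\Big(\langle e^{\ii s\Phi}\,\Xi Y^j\Omega,Y^k\Omega\rangle+\langle e^{\ii s\Phi}Y^j\Omega,\Xi Y^k\Omega\rangle\Big).
\]
Since $Y^j\Omega=O(1)$, Proposition [\ref{PROPcompare}] gives $\Xi Y^j\Omega=Y^{j+1}\Omega+O_0(\delta^{1/2})$. Thus $F_{jk}'=\ii F_{j+1,k}+\ii F_{j,k+1}+O(\delta^{1/2})$. As $Y$ is normal, $\sum_j\binom mjF_{j,m-j}(0)=\langle Z^m\Omega,\Omega\rangle$. By iteration, for each $p$ and $|s|\leq1$,
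\begin{equation}\label{final}
e^{s^2\varsigma^2/2}\langle e^{\ii s\Phi}\Omega,\Omega\rangle=\sum_{m<p}\frac{(\ii s)^m}{m!}\langle Z^m\Omega,\Omega\rangle+O(|s|^p)+O(\delta^{1/2}).
\end{equation}

The laws of $\Phi$ have bounded second moments, because $\|\Phi\Omega\|\leq2\|\Xi\Omega\|+\varsigma$. So they are tight, and their means converge whenever they converge. Let $\mu$ be a limit point. By (\ref{final}) and Proposition [\ref{PROPAiry}], the characteristic functions of $\mu$ and of $\sum_if(\mathfrak a_i)+\mathfrak g_f$ differ by $O(|s|^p)$ for every $p$. Fatou's lemma applied to symmetric difference quotients at $s=0$ shows that $\mu$ has all moments, and these then agree with the moments of $\sum_if(\mathfrak a_i)+\mathfrak g_f$. That variable has a finite exponential moment, so its moments determine its law. This proves (\ref{main}).
\end{pf}

\section{Illustration of Results for Sinusoidal Initial Data}\label{SECsin}

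\noindent For $v_\star=2\cos x$ the breaking time is $t=\frac12$. For $t>\frac12$ the critical values of $X_t(y)=y+2t\cos y$ are
\[
x_\pm=\frac\pi2\pm d(t),\qquad d(t)=\sqrt{4t^2-1}-\arccos\frac1{2t},
\]
and $\kappa=\pm\sqrt{4t^2-1}/2t$ there. As long as $d(t)<\pi$, that is until $t\approx2.30$, the shock region $[x_-,x_+]$ has not wrapped around the circle, $x_+$ is a leading front and $x_-$ is a trailing front. Theorem [\ref{THM2}] applies with
\[
\ell=\pm\Big(\tfrac12t^2q^2\sqrt{4t^2-1}\Big)^{1/3}.
\]
In the model of the Laughlin edge at filling fraction $\nu$ in Wiegmann \cite{Wie}, $2\pi\eps_1$ is the charge of one electron and $\eps_2=-\nu\eps_1$. For $\nu=\frac13$, the front $x_+$ consists of whole electron charges at the points of an Airy$_6$ process. The front $x_-$ consists of holes, each carrying minus one third of an electron charge, at the points of an Airy$_{2/3}$ process.

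\section{Comments on Results and Comparison with Previous Results}\label{SECcomments}

\subsection{Comments on Quantum Dispersive Shock Waves}
The two charges in Theorem [\ref{THM2}] were predicted from the soliton solutions of the equation by Bettelheim-Abanov-Wiegmann \cite{BAW} and Wiegmann \cite{Wie}. For free fermions, where $\beta=2$ and determinantal formulas are available, Airy behavior at a moving front was found by Bettelheim-Glazman \cite{BG} and Eisler-R\'acz \cite{ER}. Fronts of interacting systems are studied heuristically and numerically by St\'ephan \cite{Ste} and Urilyon-Scopa-Del Vecchio Del Vecchio-De Nardis \cite{USDD}. We know of no earlier determination of the front statistics of (\ref{Ham}) at any interacting coupling.

Theorem [\ref{THM1}] agrees with the quantum generalized hydrodynamics of Ruggiero-Calabrese-Doyon-Dubail \cite{RCDD}, in which a free field is carried by the evolving Fermi contour. For the rational Calogero model, Bulchandani-Essler \cite{BE} recently derived an exact transport equation from the quantum Lax matrices.

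\subsection{Comments on Classical Small Dispersion Asymptotics}
For $\hbar=0$, the weak limit (\ref{signedsum}) is due to Miller-Xu \cite{MX} and G\'erard \cite{Ger2} on the line, and to Gassot \cite{Gas} and M{\ae}hlen \cite{Mae} on the circle. For rational data on the line, Blackstone-Gassot-G\'erard-Miller \cite{BGGM} found strong asymptotics inside the shock region. Blackstone-Miller-Mitchell \cite{BMM} found, for such data, universal profiles at the edges and at the breaking point in terms of Airy and Pearcey functions. Their edge results are the closest classical analogs of Theorem [\ref{THM2}]. They rest on finite determinants of contour integrals, which we do not use. See Gassot-G\'erard-Miller \cite{GGM} for a survey.

\subsection{Comments on the Explicit Formula and Jack Measures}
The proof of Proposition [\ref{PROPexplicit}] follows G\'erard's idea \cite{Ger} of commuting the Lax pair with the shift. Closely related algebraic identities for the quantum Lax operator appear in Chapuy-Do{\l}\k{e}ga \cite{CD} and Mickler-Moll \cite{MM}.

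The laws of the conserved quantities in a coherent state are the Jack measures of Moll \cite{Moll0}, who proved limit shapes and Gaussian fluctuations for them. These laws do not depend on time. Proposition [\ref{PROPAiry}] concerns the edge of the Jack measure of $2\cos x$, the Poissonized Jack-Plancherel measure. Edge limits for Jack-Plancherel measures were obtained by Guionnet-Huang \cite{GH} for $\beta\geq1$; see also Xu \cite{Xu}. We gave a direct proof because we need moments of the operator $Z$, and because trailing fronts have $\beta<1$ when $\nu<\frac12$.

\subsection{Comments on the Interior of the Shock Region}
Theorem [\ref{THM2}] concerns one front at one time. It does not describe the microscopic state inside the shock region or at the breaking point. It also excludes critical values of $X_t$ that lie inside the shock region. Such a point has a preimage with $X_t'<0$, and Lemma [\ref{LEMlayer}] does not apply. We expect (\ref{main}) to hold there with $\varsigma_f^2$ multiplied by the number of regular preimages and $v(y_1)$ replaced by their signed sum, but we have not proved this.

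{\footnotesize
\begin{thebibliography}{99}

\bibitem{AW} A. G. Abanov and P. B. Wiegmann. Quantum hydrodynamics, the quantum Benjamin-Ono equation, and the Calogero model. \textit{Phys. Rev. Lett.} 95:076402, 2005.

\bibitem{BAW} E. Bettelheim, A. G. Abanov, and P. B. Wiegmann. Nonlinear quantum shock waves in fractional quantum Hall edge states. \textit{Phys. Rev. Lett.} 97:246401, 2006.

\bibitem{BG} E. Bettelheim and L. Glazman. Quantum ripples over a semiclassical shock. \textit{Phys. Rev. Lett.} 109:260602, 2012.

\bibitem{BGGM} E. Blackstone, L. Gassot, P. G\'erard, and P. D. Miller. The Benjamin-Ono equation in the zero-dispersion limit for rational initial data: generation of dispersive shock waves. \textit{Comm. Pure Appl. Math.}, article e70044.

\bibitem{BMM} E. Blackstone, P. D. Miller, and M. D. Mitchell. Universality in the small-dispersion limit of the Benjamin-Ono equation. arXiv:2410.21581.

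\bibitem{BE} V. B. Bulchandani and F. H. L. Essler. Microscopically exact transport equation for the quantum Calogero model. arXiv:2609.03018.

\bibitem{CD} G. Chapuy and M. Do{\l}\k{e}ga. Non-orientable branched coverings, $b$-Hurwitz numbers, and positivity for multiparametric Jack expansions. \textit{Adv. Math.} 409, 2022.

\bibitem{ER} V. Eisler and Z. R\'acz. Full counting statistics in a propagating quantum front and random matrix spectra. \textit{Phys. Rev. Lett.} 110:060602, 2013.

\bibitem{Gas} L. Gassot. Zero-dispersion limit for the Benjamin-Ono equation on the torus with bell shaped initial data. \textit{Comm. Math. Phys.} 401, 2023.

\bibitem{GGM} L. Gassot, P. G\'erard, and P. D. Miller. An explicit formula for the solution of the Benjamin-Ono equation and its applications. arXiv:2610.00770.

\bibitem{Ger} P. G\'erard. An explicit formula for the Benjamin-Ono equation. \textit{Tunis. J. Math.} 5:593--603, 2023.

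\bibitem{Ger2} P. G\'erard. The zero dispersion limit for the Benjamin-Ono equation on the line. \textit{C. R. Math.} 362, 2024.

\bibitem{GH} A. Guionnet and J. Huang. Rigidity and edge universality of discrete $\beta$-ensembles. \textit{Comm. Pure Appl. Math.} 72, 2019.

\bibitem{HH} J. W. Helton and R. E. Howe. Integral operators: commutators, traces, index and homology. In \textit{Lecture Notes in Math.} 345, Springer, 1973.

\bibitem{KR} R. R. Kallman and G.-C. Rota. On the inequality $\|f'\|^2\leq4\|f\|\,\|f''\|$. In \textit{Inequalities II}, Academic Press, 1970.

\bibitem{Kato} T. Kato. \textit{Perturbation Theory for Linear Operators}. Springer, second edition, 1976.

\bibitem{Mac} I. G. Macdonald. \textit{Symmetric Functions and Hall Polynomials}. Oxford University Press, second edition, 1995.

\bibitem{Mae} O. M{\ae}hlen. The zero-dispersion limit for the Benjamin-Ono equation on the circle. arXiv:2509.14134.

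\bibitem{MM} R. Mickler and A. Moll. Spectral theory of the Nazarov-Sklyanin Lax operator. \textit{SIGMA} 19:063, 2023.

\bibitem{MX} P. D. Miller and Z. Xu. On the zero-dispersion limit of the Benjamin-Ono Cauchy problem for positive initial data. \textit{Comm. Pure Appl. Math.} 64:205--270, 2011.

\bibitem{Moll0} A. Moll. Random partitions and the quantum Benjamin-Ono hierarchy. arXiv:1508.03063.

\bibitem{Moll1} A. Moll. Finite gap conditions and small dispersion asymptotics for the classical periodic Benjamin-Ono equation. arXiv:1901.04089.

\bibitem{NaSk} M. Nazarov and E. Sklyanin. Integrable hierarchy of the quantum Benjamin-Ono equation. \textit{SIGMA} 9:078, 2013.

\bibitem{RRV} J. A. Ram\'irez, B. Rider, and B. Vir\'ag. Beta ensembles, stochastic Airy spectrum, and a diffusion. \textit{J. Amer. Math. Soc.} 24:919--944, 2011.

\bibitem{RCDD} P. Ruggiero, P. Calabrese, B. Doyon, and J. Dubail. Quantum generalized hydrodynamics. \textit{Phys. Rev. Lett.} 124:140603, 2020.

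\bibitem{Ste} J.-M. St\'ephan. Free fermions at the edge of interacting systems. arXiv:1901.02770.

\bibitem{USDD} A. Urilyon, S. Scopa, G. Del Vecchio Del Vecchio, and J. De Nardis. Quantum fluctuating theory for one-dimensional shock waves. arXiv:2403.08875.

\bibitem{Wie} P. Wiegmann. Nonlinear hydrodynamics and fractionally quantized solitons at the fractional quantum Hall edge. \textit{Phys. Rev. Lett.} 108:206810, 2012.

\bibitem{Xu} J. Xu. Airy limit for the Jack process and topological expansion. arXiv:2609.03532.

\end{thebibliography}}

\end{document}
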